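\documentclass[a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\A}{\mathcal A}
\newcommand{\F}{\mathcal F}
\newcommand{\p}{\partial}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Gel'fand's problem for sub-Laplacians]{Focusing of waves and Gel'fand's inverse problem for sub-Laplacians}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent{\bf Abstract:}
{\it We study the recovery of a complete sub-Riemannian manifold and its density from the heat kernel on an arbitrarily small open set. We prove that every real-analytic manifold, and a generic smooth closed one, is determined by these data among all smooth sub-Riemannian manifolds. The rank may vary, the step is arbitrary, and abnormal geodesics are allowed. Unique continuation, which can fail for smooth subelliptic operators, is needed on only one of the two manifolds being compared. There we focus a wave onto a hypersurface. The part of the wave that fails to focus on the other manifold gives a sign to the integrated difference of the two operators, and a Volterra equation then forces this difference to vanish.}

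\section{Introduction}

Let $M$ be a connected smooth manifold without boundary, of dimension $n\ge2$. Let $\mu$ be a smooth positive density, and let $X_1,\dots,X_m$ be smooth vector fields that, together with their iterated Lie brackets, span every tangent space. We denote by $u=u^h$ the solution of the subelliptic wave equation
\begin{equation}\label{wave}
\begin{cases}
\p_t^2u+\A u=h\quad\text{in }\R\times M,\\
u=0\quad\text{for }t\ll0,
\end{cases}
\qquad \A=\sum_{k=1}^mX_k^*X_k,
\end{equation}
where the adjoints are taken in $L^2(M,\mu)$. The sub-Laplacian $\A$ depends only on $\mu$ and the cometric $G=\sum_kX_k\otimes X_k$. We assume that the Carnot--Carath\'eodory distance $d$ of $G$ is complete, and we call $(M,G,\mu)$ a \emph{medium}.

Let $H(t,x,x')$ be the kernel of $e^{-t\A}$ with respect to $\mu$. The data are the values of $H$ for $t>0$ and $x,x'$ in an open set $\Omega$. If $M$ is closed, they are determined by the eigenvalues of $\A$ and the restrictions to $\Omega$ of an orthonormal basis of eigenfunctions. Gel'fand's problem asks whether the data determine the medium. Neither $M\setminus\Omega$ nor the distribution spanned by the fields $X_k$ is known in advance.

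For an open set $\omega\subset M$ and $T>0$, put $M(\omega,T)=\{x:d(x,\omega)<T\}$. We say that a medium is \emph{controllable} if, for all $\omega$ and $T$,
\begin{equation}\label{control}
L^2(M(\omega,T))\subset\operatorname{cl}_{L^2(M)}\{u^h(T):h\in C_0^\infty((0,T)\times\omega)\}.
\end{equation}
Our main result requires this of one medium only.

\begin{theorem}\label{main}
Let $(M_i,G_i,\mu_i)$, $i=1,2$, be media, and assume that the first one is controllable. Let $\Phi_0:\Omega_2\to\Omega_1$ be a diffeomorphism between non-empty open sets $\Omega_i\subset M_i$ such that
\begin{equation}\label{data}
H_2(t,x,x')=H_1(t,\Phi_0(x),\Phi_0(x')),\qquad t>0,\quad x,x'\in\Omega_2.
\end{equation}
Then $\Phi_0$ extends to a diffeomorphism $\Phi:M_2\to M_1$ with $\Phi_*G_2=G_1$ and $\Phi_*\mu_2=\mu_1$.
\end{theorem}

We call a medium \emph{partially analytic} if near each point there are coordinates $x=(x_a,x_b)$ with two properties. First, the coefficients of $G$ and $\mu$ extend to smooth functions that are holomorphic in $x_a$. Second, $G(\xi,\xi)>0$ for all covectors $\xi=(0,\xi_b)\ne0$. Either group of variables may be empty. This class contains all real-analytic media, such as Carnot groups, and all smooth Riemannian ones. It also contains the smooth contact media whose Reeb flow preserves $G$ and $\mu$.

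\begin{theorem}\label{classes}
{\rm(i)} Every partially analytic medium is controllable.

{\rm(ii)} Let $M$ be closed, and let $\mathcal X_m$ be the set of all tuples $(X_1,\dots,X_m,\mu)$ as above, with the $C^\infty$ topology. The tuples that define controllable media form a dense $G_\delta$ subset of $\mathcal X_m$.
\end{theorem}

\begin{corollary}
Every real-analytic medium, and a generic smooth medium on any closed manifold, is determined among all smooth media by its heat kernel on any non-empty open set.
\end{corollary}

We do not settle the case in which neither medium is controllable. We do not know whether such media exist, but Bahouri \cite{Bah} showed that unique continuation can fail when a smooth potential is added to a sum of squares, even on the Heisenberg group.

The proof is based on the focusing method of Kirpichnikova, Korpela, Lassas and Oksanen \cite{KKLO}, which builds on \cite{BKLS,DKL}. In that method one minimises a regularised functional that, up to a constant, can be computed from the data. The minimisers produce waves that concentrate inside the unknown medium. We use such a functional to remove the tail behind a progressing wave front, and we keep track of the constant. It turns out to be the integral of the operator across the layer traversed by the front. As the tail can be removed completely in the first medium, the difference of the two integrals is a non-negative differential operator. Such an operator is controlled by its values on finitely many test functions. This allows us to close a Gr\"onwall estimate that would otherwise lose derivatives.

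For Riemannian manifolds, Gel'fand's problem was solved by the boundary control method \cite{BK,KKL}, together with Tataru's unique continuation theorem \cite{Tat}. See \cite{HLOS} for interior data on complete manifolds. Honda and Lu \cite{HL} recently treated a class of spaces with synthetic lower Ricci curvature bounds. Genuinely sub-Riemannian manifolds satisfy no such bound \cite{RS}. These proofs use unique continuation on both manifolds. Analytic continuation of the heat kernel is not a substitute, even if both media are analytic, since $\A$ need not be analytic hypoelliptic \cite{BG}. Exact controllability also fails in general \cite{Let}. The stationary Calder\'on problem for the Heisenberg sub-Laplacian is studied in \cite{Heis}. We know of no earlier result that recovers an unknown sub-Riemannian manifold from local heat, wave or spectral data.

Several ingredients come from earlier work. Reading coefficients from a wave front goes back to the Gel'fand--Levitan method and Belishev's amplitude formula \cite{Bel}. Focusing by cancellation of the tail appears in one dimension in \cite{Rose}. Layer stripping in normal coordinates is used in \cite{Esk}. In \cite{RU}, a Volterra equation for progressing waves is closed under an a priori assumption on tangential derivatives, whose role is played here by the sign obtained from focusing. Theorem \ref{classes}(i) is a local, qualitative version of results of Laurent and L\'eautaud \cite{LL2}, and part (ii) follows from it by a Baire category argument. The main new result is Theorem \ref{main}.

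The paper is organised as follows. Section \ref{defs} contains the definitions and the tools that we quote. In Section \ref{minim} we set up the minimisation problem. In Section \ref{focus} we focus the waves and prove Theorem \ref{main}. Theorem \ref{classes} is proved in Section \ref{media}. Two computations with progressing waves are given in the Appendix.

\section{Definitions}\label{defs}

\subsection{The operator $\A$}
All functions are real valued. We denote by $\A$ also its Friedrichs extension from $C_0^\infty(M)$. By H\"ormander's subelliptic estimates \cite{H67}, for every compact $K\subset M$ and every $l$ there is $k$ such that
\begin{equation}\label{subell}
\text{restriction maps $\mathcal D(\A^k)$ continuously into $C^l(K)$.}
\end{equation}
The solution of \eqref{wave} is
\[
u^h(t)=\int_{-\infty}^tS(t-t')h(t')\,dt',\qquad S(t)=\A^{-1/2}\sin(t\sqrt\A),\qquad \|S(t)\|\le|t|.
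\]
By \eqref{subell}, it is smooth when $h\in C_0^\infty(\R\times M)$.

\subsection{Travel time metric}
A Lipschitz curve $\gamma$ is \emph{subunit} if $\dot\gamma=\sum c_k(t)X_k$ with a measurable control satisfying $|c(t)|\le1$. Equivalently, for almost every $t$ we have $\xi(\dot\gamma)^2\le G(\xi,\xi)$ for all covectors $\xi$ at $\gamma(t)$. The distance $d(x,x')$ is the infimum of the durations of subunit curves from $x$ to $x'$. By the Chow--Rashevskii theorem, any two points are joined by a chain of integral curves of the fields $\pm X_k$, and $d$ induces the topology of $M$. As $d$ is complete, closed balls are compact. See \cite[Ch.~3]{ABB} for these facts. Waves have finite speed \cite{Mel,Sik}:
\begin{equation}\label{speed}
\supp u^h\subset\{(t,x):d(x,x')\le t-t'\text{ for some }(t',x')\in\supp h\}.
\end{equation}

\subsection{Controllability for the wave equation}
A function $v\in L^2(M)$ is orthogonal to all the waves in \eqref{control} if and only if $S(t)v$ vanishes on $\omega$ for $0<t<T$. Hence \eqref{control} is equivalent to the implication
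\begin{equation}\label{dual}
\cos(t\sqrt\A)v=0\text{ in }(-T,T)\times\omega\quad\Longrightarrow\quad v=0\text{ in }M(\omega,T).
\end{equation}
We need a version for local solutions.

\begin{lemma}\label{localuc}
Let the medium be controllable, let $\omega\subset V\subset M$ be open, and let $x\in V\cap\overline\omega$. Then $x$ has a neighbourhood $V'$ with the following property. If $w\in C^\infty(\R\times V)$ satisfies $(\p_t^2+\A)w=0$, $\p_tw(0)=0$ and $w|_{\R\times\omega}=0$, then $w(0)=0$ in $V'$.
\end{lemma}

\begin{proof}
Choose $\sigma>0$ and $\zeta\in C_0^\infty(V)$ so that $\zeta=1$ near the closure of the ball $B(x,3\sigma)$. Put $V'=B(x,\sigma)$. The function $\zeta w-\cos(t\sqrt\A)(\zeta w(0))$ has zero Cauchy data at $t=0$, and its source $[\A,\zeta]w$ vanishes in $B(x,3\sigma)$. By \eqref{speed}, the function vanishes in $(-2\sigma,2\sigma)\times V'$. Now apply \eqref{dual} to $v=\zeta w(0)$, and note that $V'\subset M(\omega\cap V',2\sigma)$.
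\end{proof}

\subsection{Exterior normals}\label{normals}
Let $\Sigma$ be a closed subset of a manifold. A covector $\xi\ne0$ at $z\in\Sigma$ is an \emph{exterior normal} of $\Sigma$ if $\xi=d\phi(z)$ for a smooth function $\phi$, defined near $z$, with $\phi\le\phi(z)$ on $\Sigma$. We use the theorem of Bony and Brezis \cite[Thm.~8.5.11]{H1}: if a smooth vector field $X$ satisfies $\xi(X)\le0$ for all exterior normals $\xi$, then the integral curves of $X$ that start in $\Sigma$ stay in $\Sigma$ at positive times.

\subsection{Blagovestchenskii identity}
From here to the end of Section \ref{focus} we work under the assumptions of Theorem \ref{main}. We identify $\Omega_1$ and $\Omega_2$ by $\Phi_0$ and call this set $\Omega$.

\begin{lemma}\label{isom}
We have $\mu_1=\mu_2$ on $\Omega$. There is a linear isometry $U$ from $L^2(M_1)$ into $L^2(M_2)$ such that $UF(\A_1)=F(\A_2)U$ for all bounded Borel functions $F$, and $Uv=v$ on $\Omega$ for all $v\in L^2(M_1)$.
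\end{lemma}

\begin{proof}
Write $\mu_2=a\mu_1$ on $\Omega$. For $f\in C_0^\infty(\Omega)$, \eqref{data} gives $e^{-t\A_2}f=e^{-t\A_1}(af)$ on $\Omega$. Letting $t\to0$, we obtain $a=1$. Thus $\langle e^{-t\A_i}f,f'\rangle$ is independent of $i$ for $f,f'\in C_0^\infty(\Omega)$. By uniqueness for the Laplace transform, the same is true of $\langle F(\A_i)f,f'\rangle$. Therefore
\[
U\sum_lF_l(\A_1)f_l=\sum_lF_l(\A_2)f_l,\qquad f_l\in C_0^\infty(\Omega),
\]
defines an isometry on finite sums, and it intertwines the functional calculi. The sums on the left are dense in $L^2(M_1)$, by \eqref{dual} with $\omega=\Omega$ and $T\to\infty$. Finally, $\langle Uv,f\rangle=\langle Uv,Uf\rangle=\langle v,f\rangle$ for $f\in C_0^\infty(\Omega)$.
\end{proof}

In particular, $U$ maps $\mathcal D(\A_1^k)$ into $\mathcal D(\A_2^k)$. So $Uv$ is smooth when $v\in C_0^\infty(M_1)$.

Let $O\subset M_2$ be the union of the open sets $V$ for which there is a diffeomorphism $\Phi$ from $V$ onto an open subset of $M_1$ with
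\begin{equation}\label{matched}
\Phi^*\mu_1=\mu_2\quad\text{and}\quad Uv=v\circ\Phi\quad\text{on $V$, for all }v\in L^2(M_1).
\end{equation}
We have $\Omega\subset O$. Test functions separate points, so these local maps agree on overlaps and define a local diffeomorphism $\Phi:O\to M_1$.

\begin{lemma}\label{blago}
The map $\Phi$ is injective and $\Phi_*G_2=G_1$. If we identify $O$ with $\Phi(O)$, then for all $h\in C_0^\infty(\R\times O)$ and all $t$,
\begin{equation}\label{blagoid}
u_1^h(t)=u_2^h(t)\ \text{ on }O,\qquad \|u_1^h(t)\|_{L^2(M_1)}=\|u_2^h(t)\|_{L^2(M_2)}.
\end{equation}
\end{lemma}

\begin{proof}
Let $V$ be as in \eqref{matched} and $v\in C_0^\infty(\Phi(V))$. Then $\|Uv\|_{L^2(V)}=\|v\|=\|Uv\|$, so $Uv$ vanishes outside $V$. If $x\ne x'$ had the same image, we could choose $V\ni x$ with $x'\notin\overline V$, and $v$ with $v(\Phi(x))=1$. This would give both $Uv(x')=1$ and $Uv(x')=0$. Hence $\Phi$ is injective.

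The relation $\A_2Uv=U\A_1v$ shows that $\Phi$ carries $\A_2$ to $\A_1$, and so it carries $G_2$ to $G_1$. The norm argument above, with $V=O$, gives $Uh(t)=h(t)$. Therefore $Uu_1^h(t)=u_2^h(t)$, which implies \eqref{blagoid}.
\end{proof}

\section{Minimisation problem}\label{minim}

Our aim is to show that $O=M_2$. We suppose that $O\ne M_2$ and derive a contradiction in Section \ref{focus}.

\subsection{Normal coordinates}
For $\varepsilon,\rho>0$ we write
\[
Q=\{(s,y)\in\R\times\R^{n-1}:|s|<\varepsilon,\ |y|<4\rho\},\qquad
Z=\{(s,y)\in Q:s\ge0,\ |y|\le\rho\}.
\]

\begin{lemma}\label{coords}
There are $\varepsilon,\rho>0$ and diffeomorphisms $\Psi_i$ from a neighbourhood of $\overline Q$ onto open subsets of $M_i$ such that $\Psi_2(0)\notin O$ and
\begin{itemize}
\item[(a)] in the coordinates $\Psi_i$ we have $G_i=\p_s\otimes\p_s+\sum_{j,k}g_i^{jk}(s,y)\,\p_{y^j}\otimes\p_{y^k}$;
\item[(b)] $\Psi_2(Q\setminus Z)\subset O$, and $\Phi\circ\Psi_2=\Psi_1$ on $Q\setminus Z$.
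\end{itemize}
\end{lemma}

\begin{proof}
Suppose that all exterior normals of $M_2\setminus O$ annihilate all the fields $X_k$ of the second medium. By Section \ref{normals} and the Chow--Rashevskii theorem, this non-empty set would then be all of $M_2$, which is false. Hence there are $x_2\notin O$ and a smooth function $\phi$ near $x_2$ with
\[
\phi(x_2)=0,\qquad G_2(d\phi,d\phi)>0,\qquad\{\phi>0\}\subset O.
\]

We first extend $\Phi$ across $x_2$. An integral curve $\gamma$ of one of the fields $\pm X_k$ reaches $x_2$ from the set $\{\phi>0\}$. The curve $\Phi\circ\gamma$ is subunit, so by completeness it converges to a point $x_1\in M_1$. Choose $v^0,\dots,v^n\in C_0^\infty(M_1)$ so that $(v^1,\dots,v^n)$ is a chart on a neighbourhood $V_1$ of $x_1$, $\supp v^0\subset V_1$, and $v^0(x_1)=1$. The functions $Uv^j$ are smooth and equal to $v^j\circ\Phi$ on $O$. Taking the limit along $\gamma$ gives $Uv^j(x_2)=v^j(x_1)$. The case $j=0$ shows that $\Phi(x)\in V_1$ for all $x\in O$ close to $x_2$. Thus $(Uv^1,\dots,Uv^n)$ is the coordinate expression of a smooth map $\tilde\Phi$, defined near $x_2$, that agrees with $\Phi$ on $O$. By continuity, $\tilde\Phi^*\mu_1=\mu_2$ holds at $x_2$. So $\tilde\Phi$ is a diffeomorphism near $x_2$.

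We use $\tilde\Phi$ to place both media in one chart, with $x_1=x_2=0$. In this chart $G_1$ and $G_2$ agree, with all their derivatives, on $\overline O$. Put $\phi_1=\phi-|x|^2$, so that $\{\phi_1\ge0\}\setminus\{0\}\subset O$. Let $y$ be coordinates on the hypersurface $\{\phi_1=0\}$, centred at $0$, and let
\[
\nu(y)=-G_2(d\phi_1,d\phi_1)^{-1/2}d\phi_1.
\]
Let $(\Psi_i(s,y),\xi_i(s,y))$ be the Hamiltonian trajectory of $\frac12G_i(\xi,\xi)$ starting at $\nu(y)$. We have $\p_s(\phi_1\circ\Psi_i)<0$ at $s=0$, so $\Psi_i$ is a diffeomorphism near the origin. The Hamiltonian equals $\frac12$ on all these trajectories. It follows that $\xi_i(\p_s\Psi_i)=1$, and that $\xi_i(\p_{y^j}\Psi_i)$ is constant in $s$ and hence zero. Thus $\xi_i=ds$ and $G_i\,ds=\p_s$, which is (a).

Fix a small $\rho$. For small $\varepsilon$ we have $\Psi_2(s,y)\in O$ when $-\varepsilon<s<0$ and $|y|\le4\rho$, since $\phi_1>0$ there. By compactness, we also have $\Psi_2(s,y)\in O$ when $|s|<\varepsilon$ and $\rho\le|y|\le4\rho$. Along these trajectories the two Hamiltonian vector fields agree, and (b) follows.
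\end{proof}

Write $\Psi_i^*\mu_i=\kappa_i^2\,ds\,dy$ with $\kappa_i>0$. We represent a function $v$ on $\Psi_i(Q)$ by $\kappa_i\,(v\circ\Psi_i)\in L^2(Q,ds\,dy)$. This preserves norms, and the wave operator becomes
\[
P_i=\p_t^2-\p_s^2+A_i(s),\qquad A_i(s)=-\sum_{j,k}\p_{y^j}\,g_i^{jk}\,\p_{y^k}+q_i,
\]
with a smooth real potential $q_i$. On $Q\setminus Z$ we have $\kappa_1=\kappa_2$ and $A_1=A_2$. Hence \eqref{blagoid} holds in this representation for sources in $\R\times(Q\setminus Z)$.

Let $Y=\{|y|\le\rho\}$, and define the tangential operators
\[
R(r)=\int_0^r(A_2(s)-A_1(s))\,ds,\qquad 0\le r<\varepsilon.
\]
Their coefficients are supported in $Y$. We regard $R(r)$ also as a symmetric bilinear form on $C^1(Y)$,
\begin{equation}\label{form}
R(r)[v,w]=\int_Y\big(B(\nabla v,\nabla w)+p\,vw\big)\,dy,
\end{equation}
where $B=\int_0^r(g_2-g_1)\,ds$ and $p=\int_0^r(q_2-q_1)\,ds$.

\subsection{Progressing waves}
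In both media, subunit curves in $Q$ satisfy $|\dot s|\le1$ and $|\dot y|\le C_0$ for some $C_0$. The lines $s\mapsto(s,y)$ are subunit. Fix $\ell>0$ with $10\ell<\varepsilon$ and $5C_0\ell<\rho$. Then a subunit curve of duration at most $5\ell$ that starts in $\{|s|\le4\ell,\ |y|\le3\rho\}$ stays in a compact subset of $Q$. By \eqref{speed}, the waves below are therefore supported in $Q$ at the times considered. Moreover, if such a wave has its source in $\{t\ge s+\eta\}$, then it is supported in this set.

Fix a smooth function $\chi(s)$ that vanishes for $s\le-\ell$ and equals one for $s\ge-\ell/2$. For $f\in C_0^\infty(\{|y|<2\rho\})$ and $\psi\in C_0^\infty((0,\infty))$, let $u_{i,\psi}$ be the wave in the $i$th medium produced by the source
\[
h_\psi(t,s,y)=2\chi'(s)f(y)\psi'(t-s).
\]

\begin{lemma}\label{progr}
There are $C^2$ functions $b_i$ on $\{(t,s,y)\in\R\times Q:s\le t\le2\ell\}$, depending on $f$ but not on $\psi$, such that for $t\le2\ell$,
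\begin{equation}\label{expansion}
u_{i,\psi}(t,s,y)=\chi(s)f(y)\psi(t-s)+\int_s^t\psi(t-t')\,b_i(t',s,y)\,dt'.
\end{equation}
The integral is understood to be zero if $t<s$. For $t\le\ell$, the function $b_i(t,\cdot)$ is supported in $\{s\ge-3\ell,\ |y|<3\rho\}$. In addition,
\begin{equation}\label{front}
b_1(r,r,\cdot)-b_2(r,r,\cdot)=\tfrac12R(r)f,\qquad0\le r\le\ell.
\end{equation}
\end{lemma}

The proof is in Appendix \ref{app1}. We call $b_i$ the \emph{tail} of the wave. We denote by $b_i(r)\in L^2(Q)$ the function $b_i(r,\cdot)$, extended by zero to $s>r$.

\subsection{The functionals}
Fix $f$ and $0<r\le\ell$. Let
\[
\omega=\{-4\ell<s<-3\ell,\ |y|<3\rho\},\qquad\mathcal V=L^2((-3\ell,r)\times\omega).
\]
For $\alpha>0$ and $h\in\mathcal V$ we define
\[
\F_i(h;\alpha)=\|b_i(r)+u_i^h(r)\|_{L^2(Q)}^2+\alpha\|h\|^2_{\mathcal V}.
\]
The map $h\mapsto u_i^h(r)$ is bounded, so $\F_i(\cdot\,;\alpha)$ has a unique minimiser.

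\begin{proposition}\label{constant}
For all $h\in\mathcal V$,
\begin{equation}\label{difference}
\F_2(h;\alpha)-\F_1(h;\alpha)=\tfrac12R(r)[f,f].
\end{equation}
In particular, the two functionals have the same minimiser $h_\alpha$.
\end{proposition}

\begin{proof}
By continuity we may assume that $h\in C_0^\infty((-3\ell,r)\times\omega)$. Then $h$ is supported in $\{t\ge s+\eta_0\}$ for some $\eta_0>0$, and $u_i^h(r)$ vanishes for $s>r-\eta_0$. Choose $\psi\in C_0^\infty((0,1))$ with $\psi\ge0$ and $\int\psi=1$. For $0<\eta<\min(\eta_0,r)$, put $\psi_\eta=\eta^{-1}\psi(\cdot/\eta)$. By \eqref{expansion},
\[
u_{i,\psi_\eta}(r)=\psi_\eta(r-s)f(y)+b_i^\eta,\qquad
b_i^\eta=\int_s^r\psi_\eta(r-t)\,b_i(t,s,y)\,dt.
\]
The first term and $u_i^h(r)$ have disjoint supports. Therefore
\begin{align*}
\|u_{i,\psi_\eta}(r)+u_i^h(r)\|^2={}&\|\psi_\eta\|^2\|f\|^2+\|b_i^\eta+u_i^h(r)\|^2\\
&+2\iint_{s<t<r}\psi_\eta(r-s)\psi_\eta(r-t)\,\langle f,b_i(t,s,\cdot)\rangle\,dt\,ds.
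\end{align*}
The left-hand side is independent of $i$, by \eqref{blagoid} for the source $h_{\psi_\eta}+h$. So is the first term on the right. As $\eta\to0$, we have $b_i^\eta\to b_i(r)$ in $L^2(Q)$ by dominated convergence. The last term tends to $\langle f,b_i(r,r,\cdot)\rangle$, because
\[
2\iint_{s<t<r}\psi_\eta(r-s)\psi_\eta(r-t)\,dt\,ds=1.
\]
Hence $\|b_i(r)+u_i^h(r)\|^2+\langle f,b_i(r,r,\cdot)\rangle$ is independent of $i$. Now \eqref{difference} follows from \eqref{front}.
\end{proof}

\section{Focusing of waves}\label{focus}

The next lemma says that, in the first medium, the sources $h_\alpha$ cancel the tail at time $r$ as $\alpha\to0$. What remains of the wave is the front $f(y)\delta(s-r)$.

\begin{lemma}\label{sign}
As $\alpha\to0$, we have $b_1(r)+u_1^{h_\alpha}(r)\to0$ in $L^2(Q)$, and
\[
\tfrac12R(r)[f,f]=\lim_{\alpha\to0}\|b_2(r)+u_2^{h_\alpha}(r)\|^2.
\]
Consequently, $R(r)[v,v]\ge0$ for all $v\in C^1(Y)$ and $0\le r\le\ell$.
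\end{lemma}

\begin{proof}
A point $(s,y)$ with $-3\ell\le s<r$ and $|y|<3\rho$ has distance at most $s+3\ell$ from $\omega$. Thus $b_1(r)\in L^2(M_1(\omega,r+3\ell))$. By \eqref{control} and translation in time, for every $\eta>0$ there is $h\in\mathcal V$ with $\|b_1(r)+u_1^h(r)\|^2<\eta$. Then $\F_1(h_\alpha;\alpha)\le\eta+\alpha\|h\|^2$, and so $\F_1(h_\alpha;\alpha)\to0$. This gives the first claim, and the second follows from \eqref{difference}. The last claim holds since the restrictions to $Y$ of the functions $f$ are dense in $C^1(Y)$.
\end{proof}

We use the norm $\|v\|_{C^1}=\sup_Y|v|+\sup_Y|\nabla v|$, which is submultiplicative, and put
\[
N(r)=\sup\{|R(r)[v,w]|:\|v\|_{C^1}\le1,\ \|w\|_{C^1}\le1\}.
\]
Choose $f_1,\dots,f_{2n-1}\in C_0^\infty(\{|y|<2\rho\})$ whose restrictions to $Y$ are the functions $1$, $\cos y^j$ and $\sin y^j$, $j=1,\dots,n-1$. Let
\[
E(r)=\sum_{l=1}^{2n-1}R(r)[f_l,f_l].
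\]

\begin{lemma}\label{finite}
We have $N(r)\le3E(r)$ for $0\le r\le\ell$.
\end{lemma}

\begin{proof}
We omit $r$ and use the notation of \eqref{form}. For $\zeta\in C^1(Y)$ and $\xi\in\R^{n-1}$, add the values of the quadratic form $R$ at $\zeta\cos(\xi\cdot y)$ and $\zeta\sin(\xi\cdot y)$. By Lemma \ref{sign},
\[
\int_Y\zeta^2B(\xi,\xi)\,dy+R[\zeta,\zeta]\ge0.
\]
Scaling $\xi$ shows that $B\ge0$ pointwise. Also $\int p\,dy=R[1,1]\ge0$. Since
\[
E=\int_Y\tr B\,dy+n\int_Yp\,dy,
\]
both $\int\tr B\,dy$ and $R[1,1]$ are at most $E$. Now let $\|v\|_{C^1},\|w\|_{C^1}\le1$. We have
\[
R[v,w]=\int_YB(\nabla v,\nabla w)\,dy+R[vw,1].
\]
The Cauchy--Schwarz inequality for the non-negative form $R$ gives
\[
|R[vw,1]|\le R[vw,vw]^{1/2}R[1,1]^{1/2}\le N^{1/2}E^{1/2}.
\]
Hence $N\le E+N^{1/2}E^{1/2}\le\frac32E+\frac12N$.
\end{proof}

For a bounded bilinear form $L$ on $C^1(Y)$ and $0\le s\le r\le\ell$, we write
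\begin{align*}
\Theta_r(L,s)={}&L[f,b_2(2r-s,s,\cdot)]+L[b_1(2r-s,s,\cdot),f]\\
&+\int_s^{2r-s}L[b_1(t,s,\cdot),b_2(2r-t,s,\cdot)]\,dt.
\end{align*}
In Appendix \ref{app2} we deduce from the first equality in \eqref{blagoid} the Volterra equation
\begin{equation}\label{volterra}
\tfrac12R'(r)[f,f]+\int_0^r\Theta_r(R'(s),s)\,ds=0,\qquad0\le r\le\ell.
\end{equation}

\begin{proposition}\label{layer}
We have $A_1(s)=A_2(s)$ for $-\varepsilon<s\le\ell$.
\end{proposition}

\begin{proof}
As $b_i$ is $C^2$, the map $(t,s)\mapsto b_i(t,s,\cdot)$ is $C^1$ with values in $C^1(Y)$. Therefore
\[
|\Theta_r(L,s)|+|(\p_s\Theta_r)(L,s)|\le C\|L\|,\qquad 0\le s\le r\le\ell,
\]
where $C$ depends on $f$. Since $\Theta_r$ is linear in $L$ and $R(0)=0$, integration by parts gives
\[
\int_0^r\Theta_r(R'(s),s)\,ds=\Theta_r(R(r),r)-\int_0^r(\p_s\Theta_r)(R(s),s)\,ds.
\]
We apply \eqref{volterra} to $f_1,\dots,f_{2n-1}$, add the results, and use Lemma \ref{finite}. This yields
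\[
|E'(r)|\le C\Big(N(r)+\int_0^rN(s)\,ds\Big)\le3C\Big(E(r)+\int_0^rE(s)\,ds\Big).
\]
As $E\ge0$ and $E(0)=0$, Gr\"onwall's inequality shows that $E=0$ on $[0,\ell]$. Hence $R(r)=0$ there, and we differentiate in $r$. For $s<0$ the claim is already known.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We return to the original representation of functions, and we regard $V=Q\cap\{s<\ell\}$ as a subset of both manifolds. Put $\kappa=\kappa_2/\kappa_1$. By Proposition \ref{layer}, $\A_1(\kappa v)=\kappa\A_2v$ for all $v\in C^\infty(V)$. Consider the functions
\[
w_0=\kappa-1,\qquad
w_v=\kappa\cos(t\sqrt{\A_2})Uv-\cos(t\sqrt{\A_1})v,\quad v\in C_0^\infty(M_1).
\]
They are smooth, even in $t$, and solve $(\p_t^2+\A_1)w=0$ in $\R\times V$. They vanish for $s<0$, by Lemma \ref{isom}, \eqref{matched} and Lemma \ref{coords}(b). By Lemma \ref{localuc} for the first medium, they all vanish at $t=0$ in one neighbourhood of the origin. In this neighbourhood we thus have $\mu_1=\mu_2$ and $Uv=v$. By density, the latter holds for all $v\in L^2(M_1)$. So $\Psi_1\circ\Psi_2^{-1}$ satisfies \eqref{matched} near $\Psi_2(0)$, which contradicts $\Psi_2(0)\notin O$.

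We conclude that $O=M_2$. By Lemma \ref{blago}, $\Phi$ is a diffeomorphism onto an open subset of $M_1$. It extends $\Phi_0$ and carries $(G_2,\mu_2)$ to $(G_1,\mu_1)$.

It remains to show that $\Phi$ is onto. Otherwise some subunit curve $\gamma$ in $M_1$ starts in $\Phi(M_2)$ and has a first time $t_0$ with $\gamma(t_0)\notin\Phi(M_2)$. The curve $\Phi^{-1}\circ\gamma$ is subunit on $[0,t_0)$, so it has a limit in the complete space $M_2$. The image of this limit is $\gamma(t_0)$, a contradiction.
\end{proof}

\section{Controllable media}\label{media}

We use the following uniqueness theorem of Tataru, Robbiano--Zuily and H\"ormander \cite{Tat,RZ,H97}. See \cite[Sec.~1.2]{LL1} for this formulation. Let $P$ be a second order operator on an open subset of $\R^{n_a}\times\R^{n_b}$ with real principal symbol $\sigma_P$. Assume that its coefficients are smooth, and analytic in the first group of variables in the sense of the introduction. Assume also that $\sigma_P(z,0,\zeta_b)$ is positive definite in $\zeta_b$. If $w$ is smooth and $Pw=0$, then $\sigma_P$ vanishes at every exterior normal of $\supp w$. For $n_b=0$ this is Holmgren's theorem.

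\begin{proof}[Proof of Theorem \ref{classes}(i)]
We verify \eqref{dual}. Let $w=\cos(t\sqrt\A)v$ vanish in $(-T,T)\times\omega$. We may convolve $w$ in time with an even approximate identity, at the cost of an arbitrarily small decrease of $T$. By \eqref{subell}, we may thus assume that $w$ is smooth. Let $\Sigma=\supp w$, which is symmetric in $t$. The quoted theorem, with the analytic variables $(t,x_a)$, shows that every exterior normal $(\tau,\xi)$ of $\Sigma$ satisfies $\tau^2=G(\xi,\xi)$.

Put $\theta(x)=\inf\{t\ge0:(t,x)\in\Sigma\}\in[0,\infty]$. The set
\[
\Sigma^+=\{(t,x):t>0,\ t\ge\theta(x)\}
\]
is closed in $(0,\infty)\times M$. Let $(\tau,\xi)=d\phi(t_0,x_0)$ be an exterior normal of $\Sigma^+$, with $\phi$ as in Section \ref{normals}. Then $\tau\le0$, since $\Sigma^+$ is invariant under forward translations in $t$. We claim that $(\tau,\xi)$ is an exterior normal of $\Sigma$ at $(\theta(x_0),x_0)$. If $t_0=\theta(x_0)$, this holds because $\Sigma\subset\Sigma^+$ near that point. If $t_0>\theta(x_0)$, then $\tau=0$. For $(t,x)\in\Sigma$ near $(\theta(x_0),x_0)$ we then have $\theta(x)\le|t|<t_0$, and so $\phi(t_0,x)\le\phi(t_0,x_0)$. This proves the claim.

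It follows that $\tau=-G(\xi,\xi)^{1/2}$. Hence $\tau+\sum c_k\xi(X_k)\le0$ for every constant vector $c$ with $|c|\le1$. By Section \ref{normals}, $\Sigma^+$ is invariant under the forward flow of $\p_t+\sum c_kX_k$.

Suppose that $x\in\supp v\cap M(\omega,T)$. Then $\theta(x)=0$, and some subunit curve leads from $x$ into $\omega$ in a time $T'<T$. As $\omega$ is open, we may approximate its control in $L^1$ and assume that the control is piecewise constant. Let $x'\in\omega$ be the end point. For every $\eta>0$ we have $(\eta,x)\in\Sigma^+$, and therefore $(T'+\eta,x')\in\Sigma^+$. Thus $\theta(x')<T$, which contradicts the vanishing of $w$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{classes}(ii)]
The set $\mathcal X_m$ is open in a Fr\'echet space. Give $M$ a real-analytic structure. Analytic tuples are dense in $\mathcal X_m$, and they are controllable by (i). It remains to show that controllability is a $G_\delta$ condition.

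Fix a countable base of the topology of $M$ and a reference $L^2$ norm. Let $\omega$ belong to the base, and let $K$ be the closure of an element of the base. Let $v$ belong to a fixed countable dense subset of $L^2(K)$, and let $T,\eta>0$ be rational. Consider the two conditions
\begin{itemize}
\item[(A)] $K\subset M(\omega,T)$;
\item[(B)] $\|u^h(T)-v\|<\eta$ for some $h\in C_0^\infty((0,T)\times\omega)$.
\end{itemize}

Condition (A) is open in $\mathcal X_m$. Indeed, a control that steers $x\in K$ into $\omega$ in time less than $T$ also does so for nearby points and nearby vector fields, and $K$ is compact.

Condition (B) is open as well. Fix $h$, and let $u$ and $\tilde u$ be the corresponding waves for $\A$ and for a nearby operator $\tilde\A$. Then $\tilde u-u$ is the wave for $\tilde\A$ with the source $(\A-\tilde\A)u$. As $u$ is smooth, this source tends to zero uniformly on $[0,T]\times M$ when the tuples converge. Hence $\tilde u(T)\to u(T)$ in $L^2$.

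The set where (A) implies (B) is thus the union of a closed set and an open set, and so it is a $G_\delta$. The intersection of these countably many sets contains all controllable tuples. Conversely, take a tuple in the intersection, any open $\omega_0$, and any $T_0>0$. The interiors of the sets $K$ that satisfy (A) for some $\omega\subset\omega_0$ and $T<T_0$ cover $M(\omega_0,T_0)$. A function with compact support in $M(\omega_0,T_0)$ is therefore a finite sum of functions supported in such sets $K$. By (B) and translation in time, each term is a limit of waves $u^h(T_0)$ with $h\in C_0^\infty((0,T_0)\times\omega_0)$. This proves \eqref{control}.
\end{proof}

\appendix
\section{Progressing waves}

\subsection{Proof of Lemma \ref{progr}}\label{app1}
We omit the index $i$. Let $e_k(t)=t_+^k/k!$ for $k\ge0$, and let $e_{-1}=\delta$ and $e_{-2}=\delta'$. For a smooth function $a(s,y)$,
\[
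P\big(a\,e_k(t-s)\big)=2(\p_sa)\,e_{k-1}(t-s)+\big((A-\p_s^2)a\big)\,e_k(t-s).
\]
Put $a_{-1}=\chi(s)f(y)$, and define $a_0,a_1,\dots$ by
\begin{equation}\label{transport}
2\p_sa_k=-(A-\p_s^2)a_{k-1},\qquad a_k=0\ \text{ for }s\le-\ell.
\end{equation}
Then $\tilde u=\sum_{k=-1}^Ja_k\,e_k(t-s)$ satisfies
\[
P\tilde u=2\chi'(s)f(y)\delta'(t-s)-\tilde h,\qquad\tilde h=-\big((A-\p_s^2)a_J\big)\,e_J(t-s).
\]
For $t\le2\ell$, both $\tilde u$ and $\tilde h$ are supported in $\{-\ell\le s\le t,\ y\in\supp f\}$.

Let $w$ be the wave with the source $\tilde h$, for $t\le2\ell$. This source is of class $C^{J-1}$. Given $k$, both $\tilde h$ and $w$ are therefore $C^2$ functions of $t$ with values in $\mathcal D(\A^k)$, once $J$ is large. By \eqref{subell}, we can fix $J$ so that $w$ is of class $C^2$. By \eqref{speed}, $w$ vanishes for $t\le s$. For $t\le\ell$, it is supported in $\{s\ge-3\ell,\ |y|<3\rho\}$. Define
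\[
b(t,s,y)=\sum_{k=0}^Ja_k(s,y)\frac{(t-s)^k}{k!}+w(t,s,y),\qquad s\le t\le2\ell.
\]

Let $*$ denote convolution in $t$. The function $\psi*\tilde u$ is smooth and compactly supported in $Q$ for $t\le2\ell$, so it is the wave with the source $h_\psi-\psi*\tilde h$. The function $\psi*w$ is the wave with the source $\psi*\tilde h$. Adding them gives \eqref{expansion}.

Finally, $b(r,r,\cdot)=a_0(r,\cdot)$. We subtract the equations \eqref{transport} with $k=0$ for the two media. Since $\chi=1$ wherever $A_1\ne A_2$, integration in $s$ gives \eqref{front}.\qed

\subsection{Proof of the Volterra equation \eqref{volterra}}\label{app2}
Let $0<T\le2\ell$ and $\psi,\tilde\psi\in C_0^\infty((0,\infty))$. On $\R\times Q$ consider the smooth functions
\[
w=u_{1,\psi}-u_{2,\psi},\qquad z(t)=u_{2,\tilde\psi}(T-t).
\]
By \eqref{blagoid}, $w$ is supported in $\R\times Z$, and it satisfies $P_2w=(A_2-A_1)u_{1,\psi}$. We have $P_2z=0$ for $s>-\ell/2$. By \eqref{expansion}, the supports of $w$ and $z$ meet only in the compact set $\{0\le s\le t\le T-s,\ y\in Y\}$. Hence $\int(P_2w)z=\int wP_2z=0$, that is,
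\[
\int_0^{T/2}\!\!\int_s^{T-s}R'(s)\big[u_{1,\psi}(t,s,\cdot),\,u_{2,\tilde\psi}(T-t,s,\cdot)\big]\,dt\,ds=0.
\]

Denote the left-hand side of \eqref{volterra} by $I(2r)$. This defines a continuous function $I$ on $[0,2\ell]$. We substitute \eqref{expansion} in the last integral, noting that $\chi=1$ for $s\ge0$. The product of the two fronts gives
\[
\int_0^{T/2}(\psi*\tilde\psi)(T-2s)\,R'(s)[f,f]\,ds
=\int_0^T(\psi*\tilde\psi)(T-T')\,\tfrac12R'(T'/2)[f,f]\,dT'.
\]
In the same way, the two products of a front with a tail and the product of the two tails give the three terms of $\Theta_{T'/2}(R'(s),s)$, integrated over $0<s<T'/2$. Thus
\[
\int_0^T(\psi*\tilde\psi)(T-T')\,I(T')\,dT'=0.
\]
Letting $\psi$ and $\tilde\psi$ run through approximate identities, we obtain $I(T)=0$. By continuity, also $I(0)=0$.\qed

\end{document}
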